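\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}
\title{Sums of Squares Without Poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every nonnegative form is a sum of squares of rational functions whose degrees are bounded by a tower of exponentials of fixed height. We show that no such bound holds if the denominators are required to have no real zeroes. We construct quartic forms in $n$ variables, with small integer coefficients, which become sums of squares after multiplication by a positive definite form, but for which the degree of every such multiplier is at least a tower of exponentials of height proportional to $n$. The bound already holds for multipliers that do not vanish at one prescribed point. We also show that no algorithm with elementary running time decides whether a nonnegative quartic has a bad point at the origin, or whether it is a sum of squares of formal power series.
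\end{abstract}

\maketitle

\section{Introduction}
Hilbert proved in 1888 that a nonnegative real polynomial need not be a sum of squares of polynomials. For ternary sextics and quaternary quartics, the first cases in which this happens, Blekherman showed that Cayley-Bacharach relations account for the entire difference \cite{Ble}. In general one has to allow denominators. By Artin's solution of Hilbert's 17th problem \cite{Artin}, every nonnegative form $F$ has a \textit{multiplier}: a nonzero form $S$ such that $SF$ is a sum of squares.

The degree of $S$ measures how far $F$ is from being a sum of squares, and it governs the size of the semidefinite program that finds the certificate. Lombardi, Perrucci and Roy proved that for degree $d$ and $n$ variables it is enough to take $S$ of degree at most
\begin{equation}\label{LPR}
2^{2^{2^{d^{4^n}}}},
\end{equation}
with $S$ vanishing only at zeroes of $F$ \cite{LPR}. The lower bounds in the literature are far smaller. Blekherman, Gouveia and Pfeiffer found quartics which need degree linear in $n$ \cite{BGP}, and Blekherman, Smith and Velasco found ternary forms which need degree linear in $d$ \cite{BSV}. For the related problem of refuting a system of inequalities, Grigoriev and Vorobjov gave an exponential lower bound \cite{GV}.

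The most useful multipliers are the positive definite ones, since they lead to an expression of $F$ as a sum of squares that can be evaluated at every real point. They appear in the theorems of P\'olya \cite{Polya} and Reznick \cite{Rez} on positive definite forms, and Scheiderer showed that they exist for all nonnegative ternary forms \cite{Sch2}. They do not always exist: a point at which every multiplier of $F$ vanishes is called a \textit{bad point}. Bad points were noticed by Straus, and have been studied by Choi and Lam \cite{CL}, Delzell \cite{Del}, Scheiderer \cite{Sch1} and Benoist \cite{Ben}.

Suppose that $F$ does have a positive definite multiplier. How large must it be? It is known that the exponent of a multiplier chosen in advance, such as a power of $x_1^2+\dots+x_n^2$, cannot be bounded in terms of $n$ and $d$ \cite{Rez2}. This says nothing about multipliers adapted to $F$, and for positive definite $F$ these obey the bound \eqref{LPR}. We show that once $F$ is allowed to have zeroes, no tower of exponentials of fixed height suffices, however the multiplier is chosen.

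\subsection{Main Results}
We write \textit{psd} for nonnegative and \textit{sos} for sum of squares. Define the tower function by
$$\tow(0)=1,\qquad \tow(k+1)=2^{\tow(k)}.$$
A bound is called \textit{elementary} if it is at most a tower of exponentials of fixed height.

\begin{theorem}\label{MAIN}
There is a constant $c>0$ such that for all large $n$ there is a psd quartic form $F$ in $n$ variables, with integer coefficients of absolute value $O(n^3)$, which has the following properties. Let $e=(1,0,\dots,0)$.
\begin{enumerate}
\item There is a positive definite sos form $S$ such that $SF$ is sos. In particular $F$ is a sum of squares of rational functions with no real projective poles.
\item Every form $S$ such that $S(e)\neq 0$ and $SF$ is sos has degree at least $\tow(\lfloor cn\rfloor)$.
\item If $F=\sum (P_i/Q_i)^2$ for forms $P_i,Q_i$ with $Q_i(e)\neq 0$, then one of the $Q_i$ has degree at least $\tow(\lfloor cn\rfloor)$.
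\end{enumerate}
\end{theorem}

There is no restriction on the number of squares, and by (3) it does not help to use many different denominators. The forms $F$ also have multipliers of the elementary degree \eqref{LPR}, and for large $n$ all of these vanish at $e$. Thus $e$ is not a bad point, but it looks like one in every degree below a tower. The same construction shows that bad points cannot be recognized quickly by any other method.

\begin{theorem}\label{HARD}
Given a psd polynomial $f\in\zz[x_1,\dots,x_n]$ of degree $4$, none of the following questions can be decided in elementary time:
\begin{enumerate}
\item Is the origin a bad point of $f$?
\item Is $f$ a sum of squares in the power series ring $\rr[[x_1,\dots,x_n]]$?
\item Does the homogenization of $f$ have a positive definite multiplier?
\end{enumerate}
\end{theorem}

By contrast, whether $f$ is a sum of squares of polynomials is a single semidefinite program of polynomial size. We stress that Theorem \ref{MAIN} concerns denominators that avoid a given point. It does not improve the lower bounds for unrestricted denominators.

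The mechanism is as follows. A power series whose square is dominated by $(x_1^2+x_2^2)^{2D}$ begins with a binary form of degree $2D$. The values of such a form on $D$ lines through the origin satisfy no linear relation, so one unknown power series stores $D$ independent quantities. A bounded number of conditions can force the value on each line to be the square of the value on the previous line. Two polynomials of degree $D$ and a few new variables then produce polynomials of degree $2^D$, and we repeat.

Several ingredients have older sources. Semidefinite programs that carry out repeated squaring go back to Khachiyan, and were used to evaluate arithmetic circuits by Tarasov and Vyalyi \cite{TV}. Lemma \ref{LINEARIZE} rests on the propagation of kernels in positive moment matrices, as in \cite{CF}. Using each level of a construction as the yardstick for the next is Stockmeyer's method for nonelementary lower bounds \cite{Sto}. Finally, our quartics are perturbations of the sum of squares of the equations of a variety, like the forms in Hilbert's construction and in \cite{Ble}.

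\section{Linear Matrix Inequalities over Rings}

Let $A$ be a commutative $\rr$-algebra. For a symmetric matrix $G$ over $A$ we write $G\succeq 0$ if $G=\sum v_iv_i^T$ for finitely many vectors $v_i$ over $A$. This property is preserved by homomorphisms, and it holds for a block diagonal matrix if and only if it holds for each block. We call $A$ \textit{real} if $\sum a_i^2=0$ implies that all $a_i=0$. Polynomial and power series rings over a real ring are real. We will use three facts about a real ring $A$.

\begin{enumerate}
\item[(F1)] An element $a$ is zero if and only if $a\succeq 0$ and $-a\succeq 0$.
\item[(F2)] If $G\succeq 0$ and $v^TGv=0$, then $Gv=0$.
\item[(F3)] For $q_i\in A[[\tau_1,\dots,\tau_l]]$ the order of $\sum q_i^2$ is twice the least order of the $q_i$. Hence, if $G\succeq 0$ over $A[[\tau]]$ and $\tau^{2D}$ divides $G$, then the coefficient of $\tau^{2D}$ in $G$ is $\succeq 0$ over $A$.
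\end{enumerate}

A \textit{pencil} is a symmetric matrix whose entries are affine functions of unknowns $Y=(Y_1,\dots,Y_m)$ with integer coefficients. In a \textit{parametric pencil} $P(p;Y)$ the coefficients are integer polynomials in parameters $p=(p_1,\dots,p_l)$. The \textit{size} of either one is its number of rows plus the sum of the absolute values of all integer coefficients in it. The degree in the parameters will always be bounded by an absolute constant. By (F1), a finite system of equations and matrix inequalities that are affine in $Y$ is the same as one condition $P\succeq 0$. Bounded denominators will be cleared without comment.

Parameters can be treated as unknowns, provided that their squares are supplied with them. We write
$$\widehat p=(p_1,\dots,p_l,p_1^2,\dots,p_l^2).$$

\begin{lemma}\label{LINEARIZE}
For every parametric pencil $P(p;Y)$ there is a pencil $P^\sharp(U,Y,H)$, of size at most a constant times the size of $P$, such that for all $p$ and $Y$ over a real ring
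$$P(p;Y)\succeq 0\quad\Longleftrightarrow\quad P^\sharp(\widehat p,Y,H)\succeq 0\ \text{ for some } H.$$
Each entry of $H$ can be taken to be of the form $p^\alpha$ or $p^\alpha Y_j$, or the square of such an element.
\end{lemma}
\begin{proof}
Let $\eta$ be an unknown or the constant $1$. Introduce new unknowns $\eta',\eta''$ and the condition
$$\begin{pmatrix}1&U_i&\eta\\ U_i&U_{l+i}&\eta'\\ \eta&\eta'&\eta''\end{pmatrix}\succeq 0.$$
Suppose that $U=\widehat p$. Applying (F2) to the vector $(p_i,-1,0)$ we find $\eta'=p_i\eta$. Conversely, for $\eta'=p_i\eta$ and $\eta''=\eta^2$ the matrix is $vv^T$ with $v=(1,p_i,\eta)$. A bounded number of these blocks therefore replaces any term $p^\alpha$ or $p^\alpha Y_j$ of $P$ by an unknown.
\end{proof}

We call $P^\sharp$ the \textit{linearization} of $P$. If the parameters are the variables $X$ of a polynomial ring, then linearizing and substituting $\widehat X$ for $U$ gives a condition
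\begin{equation}\label{PROBLEM}
L(X;Y)=L_0(X)+Y_1L_1+\dots+Y_mL_m\succeq 0,
\end{equation}
where $L_1,\dots,L_m$ are integer matrices and the entries of $L_0$ are integer combinations of $1$, the $X_i$ and the $X_i^2$. We call \eqref{PROBLEM} a \textit{standard system}. Unknowns that do not occur are dropped, so that all $L_j\neq 0$. A solution over $\rr[[X]]$ will be called \textit{formal}.

\section{Iteration Along Lines}

In this section we build a system of fixed size that performs $D-1$ steps of a given recursion. Let $X'$ be a list of variables. A \textit{recursion} consists of a pencil
$$T(U,V,H)=T_0+T_1(U,V,H),\qquad T_0 \text{ constant},\quad T_1\text{ linear},$$
and sequences of vectors $u_1,u_2,\dots$ and $h_1,h_2,\dots$ over $\rr[X']$, where $u_1$ has rational coefficients, such that for all $j$:
\begin{enumerate}
\item[(R1)] $T(u_j,u_{j+1},h_j)\succeq 0$ over $\rr[X']$;
\item[(R2)] if $T(u_j,V,H)\succeq 0$ over $\rr[[X']]$, then $V=u_{j+1}$.
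\end{enumerate}

A \textit{block} consists of four new variables $x=(x_1,x_2)$ and $y=(y_1,y_2)$. For $D\geq 2$ define the \textit{state} $\sigma_D(x,y)=(a,b,p,q,c,s)$ by
$$a+ib=(x_1+ix_2)^D,\qquad p=(16|x|^2)^D,\qquad q=(16|y|^2)^D,\qquad c+is=e^{i\pi/D}.$$

We now attach to a recursion its \textit{iteration system}. The parameters are $a,b,p,q,c,s$ and the variables $x,y,X'$. Put
$$r=a^2+b^2,\qquad \rho x=(cx_1-sx_2,\ sx_1+cx_2).$$
The unknowns are vectors $U,V,H,O$ and a symmetric matrix $G$. We call $O$ the \textit{output}. For every entry $E$ of $U$ or $H$ and every entry $E'$ of $V$ we require
\begin{equation}\label{G1}
\begin{pmatrix}p^2&E\\E&*\end{pmatrix}\succeq 0,\qquad \begin{pmatrix}q^2&E'\\E'&*\end{pmatrix}\succeq 0,
\end{equation}
where each $*$ is a new unknown. We further require $G\succeq 0$ and
\begin{align}
U&\equiv V &&\bmod\ (x-y),\label{G2}\\
x_2\big(G-rT_0-T_1(U,V,H)\big)&\equiv 0&&\bmod\ (b,\ y-\rho x),\label{G3}\\
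V&\equiv r\,u_1&&\bmod\ (x_2,\ y-\rho x),\label{G4}\\
U&\equiv r\,O&&\bmod\ (x_2,\ y).\label{G5}
\end{align}
In these ideals a vector stands for its two entries. The congruences are read entry by entry, and each is written as an equation in which the coefficients of the generators are new unknowns, called \textit{cofactors}. Thus the iteration system is a parametric pencil, and it does not depend on $D$.

For the rest of the section we substitute $\sigma_D(x,y)$ for the six parameters, and we let
$$\xi_j=\big(\cos (j\pi/D),\ \sin (j\pi/D)\big).$$
Then $r=|x|^{2D}$, $\rho\xi_j=\xi_{j+1}$ and $\xi_D=-\xi_0$. The binary form $b$ has the $D$ simple projective zeroes $\xi_1,\dots,\xi_D$.

\begin{prop}\label{SOUND}
In every solution of the iteration system over $\rr[[X',x,y]]$ we have $O|_{x=y=0}=u_D$.
\end{prop}
\begin{proof}
By \eqref{G1}, for an entry $E$ of $U$ or $H$ we can write $p^2=\sum\alpha_i^2$ and $E=\sum\alpha_i\beta_i$. The order of $p^2$ in $x$ is $4D$, so by (F3) all $\alpha_i$ lie in the ideal $(x)^{2D}$, and so does $E$. Similarly the entries of $V$ lie in $(y)^{2D}$.

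Now expand in $x,y$ with coefficients in $\rr[[X']]$. The series $U,H,V$ have no terms of degree below $2D$, and their parts of degree $2D$ are forms $U^\circ(x)$, $H^\circ(x)$, $V^\circ(y)$ that involve only the variables shown. Setting $y=x$ in \eqref{G2} we see that $V^\circ=U^\circ$.

Substitute $x=\tau\xi_j$ and $y=\tau\xi_{j+1}$, where $\tau$ is a new variable. This sends $b$ and $y-\rho x$ to zero and $r$ to $\tau^{2D}$. For $j=0$ it also sends $x_2$ to zero, and \eqref{G4} gives $U^\circ(\xi_1)=u_1$. For $1\leq j\leq D-1$ the image of $x_2$ is nonzero, so by \eqref{G3} the image of $G$ is
$$\tau^{2D}\,T\big(U^\circ(\xi_j),U^\circ(\xi_{j+1}),H^\circ(\xi_j)\big)+\text{higher order terms}.$$
By (F3) the leading coefficient is $\succeq 0$. Induction and (R2) now show that $U^\circ(\xi_j)=u_j$ for $1\leq j\leq D$. The form $U^\circ$ has even degree, and therefore $U^\circ(\xi_0)=u_D$. Substituting $x=\tau\xi_0$ and $y=0$ in \eqref{G5} and comparing coefficients of $\tau^{2D}$ finishes the proof.
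\end{proof}

We also need a solution. The estimate in the next proposition is what keeps the coefficients of our quartics small.

\begin{prop}\label{COMPLETE}
The iteration system has a solution over $\rr[X',x,y]$ with $O=u_D$. Moreover, there is an absolute constant $\delta\leq 1/8$, the reciprocal of an integer, for which this solution has the following property. Suppose that $\beta\geq 1$ bounds the size of $T$ and the absolute values of the entries of $u_j,h_j$, $j\leq D$, at some real point $X'$. Then at this point all unknowns have absolute value at most $\beta^2$ whenever $|x_i|,|y_i|\leq\delta$.
\end{prop}
\begin{proof}
For $1\leq j\leq D$ let $\ell_j=x_1\sin(j\pi/D)-x_2\cos(j\pi/D)$ and
$$\psi_j(x)=|x|^2\prod_{i\neq j}\left(\frac{\ell_i(x)}{\ell_i(\xi_j)}\right)^2.$$
This is an sos form of degree $2D$ which equals $1$ at $\xi_j$ and vanishes at the other points $\xi_i$, $1\leq i\leq D$. Put $O=u_D$ and
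$$U=\sum_{j=1}^D u_j\psi_j(x),\quad V=\sum_{j=1}^D u_j\psi_j(y),\quad H=\sum_{j=1}^{D-1} h_j\psi_j(x),\quad G=\sum_{j=1}^{D-1}T(u_j,u_{j+1},h_j)\psi_j(x).$$
Then $G\succeq 0$ by (R1), and \eqref{G2}, \eqref{G4} and \eqref{G5} are immediate. Modulo $y-\rho x$, each entry of the left side of \eqref{G3} is a form in $x$ of degree $2D+1$, with coefficients in $\rr[X']$, that vanishes at $\xi_1,\dots,\xi_D$. It is therefore divisible by $b$.

For \eqref{G1} let $m_k=x_1^kx_2^{2D-k}$ and $\mu_k=16^D\binom{2D}{k}^{1/2}$, so that $p^2=\sum_k(\mu_km_k)^2$. If $E=\sum\gamma_km_k$, then the vectors $(\mu_km_k,\gamma_k/\mu_k)$ give the required matrix, with $*=\sum(\gamma_k/\mu_k)^2$. The entries of $V$ are treated in the same way.

For the estimate, fix the point $X'$ and let $\norm{\cdot}$ be the sum of the absolute values of the coefficients of a polynomial in $x,y$. We have $\norm{\ell_i}\leq\sqrt2$ and $\prod_{i\neq j}|\ell_i(\xi_j)|=D/2^{D-1}$, and hence $\sum_j\norm{\psi_j}\leq 8^D$. The entries of $U,V,H$ thus have norm at most $8^D\beta$, and each $*$ is at most $\beta^2$.

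Apart from $O$ and the $*$, every unknown is a form in $x,y$ of degree at least $D$. We claim that its norm is at most $C^D\beta^2$ for an absolute constant $C$. Such a bound is clear for $U,V,H,G$ and for both sides of the congruences. The cofactors are obtained from these forms by at most three divisions with remainder. Division by $x_2$ does not increase the norm. Division by $y_i-\ell(x)$, where $\ell$ is linear and $\norm{\ell}\leq 2$, multiplies it by at most a constant to the power $D$. So does the exact division by $b$, since $\norm{b}\geq1$ and binary forms satisfy Mahler's inequality $\norm{P}\norm{Q}\leq 2^{\deg PQ}\norm{PQ}$ \cite{Mah}. This proves the claim, and any $\delta\leq 1/C$ has the desired property.
\end{proof}

We fix this $\delta$ for the rest of the paper.

\section{Towers}

\subsection{Repeated Squaring}
We first check that states themselves can be computed by a recursion. Let $(x',y')$ be a block of variables contained in $X'$.

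\begin{lemma}\label{SQUARE}
There is a recursion with $u_j=\widehat\sigma_{2^j}(x',y')$. The entries of all $u_j$ and $h_j$ have absolute value at most $1$ when $|x'_i|,|y'_i|\leq 1/8$. The same pencil gives a recursion if $x',y'$ are replaced by polynomials with rational coefficients.
\end{lemma}
\begin{proof}
Take parameters $(a,b,p,q,c,s)$ and twelve unknowns $V=(a',\dots,s',a'',\dots,s'')$. Impose the conditions
\begin{gather*}
a'=a^2-b^2,\qquad b'=2ab,\qquad p'=p^2,\qquad q'=q^2,\\
a''=(a^2-b^2)^2,\qquad b''=4a^2b^2,\qquad p''=p^4,\qquad q''=q^4,\qquad 2c''=1+c,\qquad 2s''=1-c,\\
\begin{pmatrix}1&c'\\c'&c''\end{pmatrix}\succeq0,\qquad
\begin{pmatrix}1&s'\\s'&s''\end{pmatrix}\succeq0,\qquad
\begin{pmatrix}c'&s\\s&2ss'\end{pmatrix}\succeq0.
\end{gather*}
Suppose that the parameters are equal to $\sigma_D(x',y')$ with $D\geq 2$. Then $V=\widehat\sigma_{2D}(x',y')$ is a solution. We claim that it is the only one over $\rr[[X']]$. Only $c'$ and $s'$ are in question. Choose an ordering of the fraction field of $\rr[[X']]$, and let $\theta=\pi/(2D)$. Since $s=\sin 2\theta>0$, the three matrices give
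$$0\leq c'\leq\cos\theta,\qquad 0\leq s'\leq \sin\theta,\qquad c's'\geq s/2=\cos\theta\sin\theta$$
in this ordering. Therefore $c'=\cos\theta$ and $s'=\sin\theta$. Now let $T$ be the linearization of this system. The entries of the states are at most $1$ in absolute value on the given set, and by Lemma \ref{LINEARIZE} so are the entries of the $h_j$.
\end{proof}

\subsection{Composing Iteration Systems}
Let $B_1,\dots,B_k$ be blocks, let $z$ be one more variable, and put $X=(B_1,\dots,B_k,z)$. Suppose that we are given a recursion $(T,u_j,h_j)$ over $\rr[z]$, which we call the \textit{final recursion}.

The \textit{tower system} of height $k$ has unknown vectors $O_0,\dots,O_k$ and the equation $O_0=\widehat\sigma_2(B_1)$. For each $1\leq i\leq k$ it contains an iteration system on the block $B_i$, with $X'=(B_{i+1},\dots,B_k,z)$ and with output $O_i$. For $i<k$ this system belongs to the recursion of Lemma \ref{SQUARE} in the block $B_{i+1}$, and for $i=k$ it belongs to the final recursion. We linearize the $i$-th system and substitute $O_{i-1}$ for the twelve unknowns that stand for $a,b,p,q,c,s$ and their squares. We also linearize with respect to $X$. The result is a standard system. For a fixed final recursion it has size $O(k)$.

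\begin{prop}\label{TOWER}
Every formal solution of the tower system satisfies
$$O_k|_{B_1=\dots=B_k=0}=u_{\tow(k)}.$$
There is a solution over $\rr[X]$ with $O_k=u_{\tow(k)}$. If the entries of the vectors $u_j,h_j$ of the final recursion have absolute value at most $1$ for $|z|\leq\delta$, then on the ball $|X|\leq\delta$ this solution is bounded by a fixed polynomial in the size of $T$, independently of $k$.
\end{prop}
\begin{proof}
Take a formal solution. We claim that for $1\leq i\leq k$
$$O_{i-1}|_{B_1=\dots=B_{i-1}=0}=\widehat\sigma_{\tow(i)}(B_i).$$
For $i=1$ this is the first equation. Suppose that it holds for $i$, and set $B_1,\dots,B_{i-1}$ equal to zero. These variables do not occur in the coefficients of the $i$-th system. By Lemma \ref{LINEARIZE} we obtain a solution of the $i$-th iteration system with parameters $\sigma_D(B_i)$, where $D=\tow(i)$. Now apply Proposition \ref{SOUND}. For $i<k$ it says that $O_i$ becomes $\widehat\sigma_{2^D}(B_{i+1})$ when we also set $B_i=0$, which is the claim for $i+1$. For $i=k$ it gives the first assertion.

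Conversely, let $O_{i-1}=\widehat\sigma_{\tow(i)}(B_i)$ for $1\leq i\leq k$. Solve the $i$-th iteration system by Proposition \ref{COMPLETE}, and extend the solution to the linearization by Lemma \ref{LINEARIZE}. All parameters have absolute value at most $1$ on the ball, so the bound follows from these two statements.
\end{proof}

\section{From Matrix Inequalities to Quartics}

Consider a standard system \eqref{PROBLEM} of size at most $N$, and let $M$ be an integer, with $N,M\geq 2$. We will construct a quartic whose sos representations near the origin encode the solutions of the system.

Its variables are $X$, a variable $w_a$ for each row $a$ of $L$, a variable $w_{ai}$ for each pair such that $X_i$ occurs in row $a$ of $L_0$, variables $v_j,v'_j$ for $1\leq j\leq m$, and two variables $\varepsilon,t$. We may also add any number of dummy variables. Let $Z$ be the list of all variables, let $w=(w_a)$, and define the quadrics
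$$g_0=2\delta^{-1}|Z|^2-t,\qquad g_{ai}=w_{ai}-X_iw_a,\qquad g_j=w^TL_jw+2v_jv'_j\quad(1\leq j\leq m).$$
We use the index $\gamma$ to run through all of the $g_{ai}$ and $g_j$, excluding $g_0$. In $w^TL_0(X)w$ replace each $X_iw_aw_b$ by $w_{ai}w_b$ and each $X_i^2w_aw_b$ by $w_{ai}w_{bi}$. This gives a quadratic form $P_0$ with integer coefficients. Let $K=2NM$ and
\begin{equation}\label{QUARTIC}
P=P_0+M\sum_j\big(v_j^2+v_j'^2\big),\qquad f=K\Big(g_0^2+\sum_\gamma g_\gamma^2+\varepsilon^4\Big)+\varepsilon^2P.
\end{equation}
Let $F$ be the homogenization of $f$ with a new variable $Z_0$.

\begin{prop}\label{UPPER}
Suppose that at each real point $X$ with $|X|\leq\delta$ the system has a real solution with all $|Y_j|<M$. Then $F$ is psd. If such solutions are given by a single solution over the ring $\rr[X][(1+z^2)^{-1}]$, where $z$ is one of the $X_i$, then there is a positive definite sos form $S$ such that $SF$ is sos.
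\end{prop}
\begin{proof}
We have $|P|\leq(N+M)|Z|^2$. If $|Z|\geq\delta$ then $g_0\geq|Z|^2$, and so $f\geq (K-N-M)|Z|^4\geq|Z|^4$. In particular $F$ has no real projective zeroes with $Z_0=0$.

By construction $P_0=w^TL_0(X)w+\sum\eta_{ai}g_{ai}$, for polynomials $\eta_{ai}$ with $\sum|\eta_{ai}|\leq 2N$ on the unit ball. Given any $Y$, put $\eta_j=-Y_j$. Then
$$P=\Sigma_Y+\sum_\gamma\eta_\gamma g_\gamma,\qquad \Sigma_Y=w^TL(X;Y)w+\sum_j\left(\frac{M+Y_j}{2}(v_j+v'_j)^2+\frac{M-Y_j}{2}(v_j-v'_j)^2\right).$$
Completing the squares we get
\begin{equation}\label{SQUARES}
f=Kg_0^2+K\sum_\gamma\Big(g_\gamma+\frac{\varepsilon^2\eta_\gamma}{2K}\Big)^2+\varepsilon^2\Sigma_Y+\Big(K-\frac{1}{4K}\sum_\gamma\eta_\gamma^2\Big)\varepsilon^4.
\end{equation}
For $|Z|\leq\delta$ choose $Y$ as in the hypothesis. Then $\sum\eta_\gamma^2\leq(3NM)^2<4K^2$, so the last coefficient is positive, and so are the $M\pm Y_j$. Thus $F$ is psd.

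Under the second hypothesis, \eqref{SQUARES} is an identity over $\rr[Z][(1+z^2)^{-1}]$ in which $w^TLw$ is a sum of squares. Multiply it by a large even power of $1+z^2$ and homogenize. We obtain
$$S_0F=\sum\Phi_iQ_i^2,$$
where $S_0$ is a psd form of degree at least $4$, the $\Phi_i$ are forms of a common even degree $2l+4$, and $S_0$ and the $\Phi_i$ are positive at all real projective zeroes of $F$. Let $\omega=Z_0^2+|Z|^2$. By compactness, the forms $\Phi_i+\lambda\omega^lF$ are positive definite for large $\lambda>0$. Put
$$S_1=S_0+\lambda\omega^l\sum Q_i^2+\omega^{l'}F,$$
with $l'$ chosen to make $S_1$ homogeneous. Then $S_1$ is positive definite and
$$S_1F=\sum(\Phi_i+\lambda\omega^lF)Q_i^2+\omega^{l'}F^2.$$
By Reznick's theorem \cite{Rez}, a positive definite form becomes sos after multiplication by any sufficiently high power of $\omega$. We can therefore take $S$ to be $S_1$ times a power of $\omega$.
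\end{proof}

For the converse we need a simple observation about the quadrics $g_j$.

\begin{lemma}\label{SPAN}
A real quadratic form $Q$ in $w,v,v'$ that vanishes at all common real zeroes of $g_1,\dots,g_m$ is a linear combination of $g_1,\dots,g_m$.
\end{lemma}
\begin{proof}
The zero set is invariant under the scalings $(v_j,v'_j)\mapsto(\lambda_jv_j,\lambda_j^{-1}v'_j)$, so each weight component of $Q$ vanishes on it. A component of nonzero weight has the form $v_j\ell(w)$ or $v'_j\ell(w)$, or is a multiple of one monomial in $v,v'$. Since $L_j\neq0$, a general $w$ extends to a common zero with all $v_j,v'_j$ nonzero, and hence these components are zero. Modulo the $g_j$, the component of weight zero is a form in $w$ alone. It vanishes for every $w$, so it is zero as well.
\end{proof}

For $\varphi\in\rr[[Z]]$ define $\tilde\varphi\in\rr[[X]][[w,v,v',\varepsilon]]$ as follows. Set the dummy variables to zero, substitute $w_{ai}=X_iw_a$, and substitute for $t$ the unique power series without constant term that then solves $g_0=0$.

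\begin{prop}\label{LOWER}
Suppose that $f=\sum_\nu\varphi_\nu^2$ in $\rr[[Z]]$. Let $c_\nu,d_{\nu j}\in\rr[[X]]$ be the coefficients of $\varepsilon^2$ and of $v_jv'_j$ in $\tilde\varphi_\nu$. Then
$$Y_j=-\sum_\nu c_\nu d_{\nu j}$$
is a formal solution of the system.
\end{prop}
\begin{proof}
We have
\begin{equation}\label{RESTRICT}
\sum_\nu\tilde\varphi_\nu^{\,2}=K\sum_{j=1}^m g_j^2+K\varepsilon^4+\varepsilon^2\Big(w^TL_0(X)w+M\sum_j\big(v_j^2+v_j'^2\big)\Big).
\end{equation}
The right side is homogeneous of degree $4$ in $w,v,v',\varepsilon$. By (F3) each $\tilde\varphi_\nu$ has order at least $2$ in these variables, and the quadratic parts satisfy the same identity. Write them as $Q_\nu+\varepsilon\Lambda_\nu+\varepsilon^2c_\nu$, with $Q_\nu$ quadratic and $\Lambda_\nu$ linear in $w,v,v'$.

Setting $\varepsilon=0$ gives $\sum Q_\nu^2=K\sum g_j^2$, so each $Q_\nu$ vanishes at the common real zeroes of the $g_j$. We apply Lemma \ref{SPAN} to the coefficient of each monomial in $X$ and find that $2Q_\nu=\sum_jd_{\nu j}g_j$. Now take the coefficient of $\varepsilon^2$ and set $v=v'=0$:
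$$w^TL_0(X)w=\sum_\nu\Lambda_\nu(w,0,0)^2+\sum_{\nu,j}c_\nu d_{\nu j}\,w^TL_jw.$$
This says precisely that $L(X;Y)\succeq0$.
\end{proof}

\section{Proofs of Main Theorems}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Consider the tower system of height $k$. As the final recursion take the one of Lemma \ref{SQUARE} with
$$x'=(1/8,\ z/8),\qquad y'=(1/8,\ 0).$$
Let $D=\tow(k+1)$. Then $u_{\tow(k)}=\widehat\sigma_D(x',y')$, and this state has $p=4^{-D}(1+z^2)^D$ and $q=4^{-D}$. Add one more unknown $W$ and the equation $pW=q$, linearized using the corresponding entries of $O_k$. We obtain a standard system of size $O(k)$. By Proposition \ref{TOWER} and Lemma \ref{LINEARIZE}, it has a solution over $\rr[X][(1+z^2)^{-1}]$ that is bounded by an absolute constant on the ball $|X|\leq\delta$, and every formal solution satisfies
\begin{equation}\label{POLE}
W|_{B_1=\dots=B_k=0}=\frac{1}{(1+z^2)^D}.
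\end{equation}

Let $M\geq2$ be an integer larger than this constant, and define $f$ and $F$ by \eqref{QUARTIC}. The form $F$ has at most $k/c$ variables, for an absolute constant $c>0$. Given $n$, we take $k=\lfloor cn\rfloor$ and add dummy variables until there are exactly $n$, listing $Z_0$ first. The coefficients of $F$ are $O(n^3)$, and (1) follows from Proposition \ref{UPPER}.

Now suppose that
\begin{equation}\label{REP}
f=\sum_\nu\frac{R_\nu^2}{S_\nu},\qquad R_\nu,S_\nu\in\rr[Z],\quad S_\nu(0)>0.
\end{equation}
We claim that some $S_\nu$ has degree at least $D$. The multiplier in (2) is psd, so it gives \eqref{REP} with all $S_\nu$ equal to its dehomogenization. In (3) we can take $S_\nu$ to be the dehomogenization of $Q_\nu^2$. Since $D/2\geq\tow(k)$, the claim implies both statements.

Apply Proposition \ref{LOWER} to the power series $\varphi_\nu=R_\nu/\sqrt{S_\nu}$. As we saw there, $\tilde\varphi_\nu$ has order at least $2$ in $w,v,v',\varepsilon$. Its quadratic part is therefore the quadratic part of $\tilde R_\nu$, divided by the square root of the part of $\tilde S_\nu$ of degree zero in these variables.

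Set $B_1=\dots=B_k=0$. In the $(z,t)$-plane the equation $g_0=0$ defines the circle
$$\Gamma:\quad 2\delta^{-1}(z^2+t^2)=t,$$
and its branch through the origin embeds the function field $\rr(\Gamma)$ in $\rr((z))$. The part of degree zero of $\tilde S_\nu$ becomes the restriction $S_\nu|_\Gamma$, which is nonzero because $S_\nu(0)>0$. Let $\Delta=\partial g_0/\partial t=4\delta^{-1}t-1$. By implicit differentiation, all coefficients of $\tilde R_\nu$ with respect to $w,v,v',\varepsilon$ lie in $\rr[\Gamma][\Delta^{-1}]$. Thus Proposition \ref{LOWER} and \eqref{POLE} give an identity
$$\frac{1}{(1+z^2)^D}=\sum_\nu\frac{A_\nu}{S_\nu|_\Gamma},\qquad A_\nu\in\rr[\Gamma][\Delta^{-1}].$$

Let $\zeta$ be a complex point of $\Gamma$ with $z=i$. On $\Gamma$ we have $\Delta^2=1-16\delta^{-2}z^2$, so $\Delta(\zeta)\neq0$. The $A_\nu$ are therefore regular at $\zeta$, while the left side has a pole of order $D$. It follows that some $S_\nu|_\Gamma$ vanishes to order at least $D$ at $\zeta$, and hence also at $\bar\zeta$. Since $\Gamma$ is an irreducible conic, B\'ezout's theorem gives $2D\leq2\deg S_\nu$.
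\end{proof}

For Theorem \ref{HARD} we change the final recursion. A \textit{two-counter machine} has instructions $1,\dots,l$ and two counters with values in the nonnegative integers. It starts at instruction $1$ with both counters zero. Instruction $l$ is the halting instruction, and it changes nothing. Each of the others either increments a counter and jumps to a given instruction, or tests a counter, decrements it if it is positive, and jumps to an instruction that depends on the outcome of the test. No algorithm decides in elementary time whether a machine with $l$ instructions halts in fewer than $\tow(l)$ steps. This is a standard consequence of Minsky's simulation of Turing machines \cite{Min} and the time hierarchy theorem; see \cite{Schmitz}.

\begin{proof}[Proof of Theorem \ref{HARD}]
We encode a configuration of a machine by the indicator vector $\chi\in\{0,1\}^l$ of the current instruction and by $\kappa_i=2^{-n_i}$, where $n_1,n_2$ are the counters. Treat $(\chi,\kappa)$ as parameters. The conditions
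$$(1-\kappa_i)E_i=0,\qquad E_i-2\kappa_i+1\succeq0,\qquad 1-E_i\succeq0$$
have a unique solution over any real ring: $E_i=1$ if $n_i=0$, and $E_i=0$ otherwise. The entries of the next configuration and their squares are affine functions of $E_1,E_2$, whose coefficients have degree at most $3$ in the parameters. For instance, if instruction $j$ tests counter $i$, then it contributes $\chi_j\kappa_i(2-E_i)$ to the next value of $\kappa_i$ and $\chi_j\kappa_i^2(4-3E_i)$ to its square. By Lemma \ref{LINEARIZE} we obtain a recursion of size $O(l)$ in which $u_j$ lists the entries of the configuration after $j-1$ steps and their squares. All entries of $u_j$ and $h_j$ lie in $[0,1]$.

Form the tower system of height $k=l$ with this final recursion, and add the equation stating that the entry $\chi_l$ of $O_k$ equals $1$. Let $f$ be the quartic \eqref{QUARTIC}, where $M$ is a sufficiently large fixed polynomial in $l$. It can be computed from the machine in polynomial time. Let $D=\tow(l)$.

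We first show that $f$ is psd, whether or not the machine halts. Let $u^*$ encode the halting instruction with both counters zero. The constant sequence $u^*,u^*,\dots$ is also a recursion for the same pencil. Fix a real point $X$ with $|X|\leq\delta$, and let $(x,y)$ be its last block. We solve the first $k-1$ iteration systems as in Proposition \ref{TOWER}, and we look for a real solution of the last one with $O_k=u^*$.

Proposition \ref{COMPLETE} provides two candidates. The first comes from the true run of the machine, with its output replaced by $u^*$. It satisfies all conditions except \eqref{G5}. The second comes from the constant sequence, and it satisfies all conditions except \eqref{G4}. In both cases the errors have absolute value at most $r=|x|^{2D}$, so there is nothing to do if $x=0$. Otherwise $|y|+|y-\rho x|\geq|x|$, so some entry of $y$ or of $y-\rho x$ has absolute value at least $|x|/4$. In the first case we repair \eqref{G5} in the first candidate, and in the second case we repair \eqref{G4} in the second, by changing the cofactors of this entry. The changes are at most $4r/|x|\leq4$. By Lemma \ref{LINEARIZE} the standard system has a real solution at $X$ that is bounded by a polynomial in $l$. Thus $f$ is psd by Proposition \ref{UPPER}.

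Suppose that the machine halts in fewer than $D$ steps. Then the polynomial solution of Proposition \ref{TOWER} satisfies the added equation, and by Proposition \ref{UPPER} the homogenization of $f$ has a positive definite multiplier. In particular the origin is not a bad point, and $f$ is sos in $\rr[[Z]]$.

Suppose that it does not. Then by Proposition \ref{TOWER} the system has no formal solution, and by Proposition \ref{LOWER} the polynomial $f$ is not sos in $\rr[[Z]]$. A multiplier that is nonzero at the origin is the square of a unit of $\rr[[Z]]$, so there is no such multiplier. The origin is then a bad point, and there is no positive definite multiplier. An answer to any one of the three questions therefore tells us whether the machine halts in fewer than $\tow(l)$ steps.
\end{proof}

Each exponential in our construction uses up a block of variables, because the output of an iteration system is determined only after its block has been set to zero. We have not proved an upper bound to match Theorem \ref{MAIN}, but we expect that this loss of dimension cannot be avoided.

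\begin{conj}
There is a constant $C$ such that every quartic form in $n$ variables that has a positive definite multiplier has one of degree at most $\tow(Cn)$.
\end{conj}

\end{document}
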